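\documentclass[journal,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{cite,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\proofin}[1]{\par\hfill{\normalfont\footnotesize\fbox{Proof in Appendix~\ref{#1}}}}
\newcommand{\E}{\mathbb E}
\newcommand{\calC}{\mathcal C}
\newcommand{\calU}{\mathcal U}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calT}{\mathcal T}
\newcommand{\calJ}{\mathcal J}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\con}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\artanh}{artanh}
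\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Capacity from Code Symmetry\\on Symmetric Channels at Rates up to $4/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the symmetry group of a binary linear code suffices to make it achieve capacity beyond the erasure channel. We consider doubly transitive codes whose point stabiliser satisfies a quasirandomness condition. They include every affine-invariant code of length $2^m$ with $m$ prime, and every code invariant under a special affine group in dimension at least two. At every rate up to $4/5$, we prove that these codes achieve capacity under bitwise decoding on every binary memoryless symmetric channel. Nothing is assumed about weights, subcodes or nesting. The proof isolates the asymptotically Gaussian component of the extrinsic estimator of a bit and bounds its share of the variance in two ways. A first-order optimality condition places this share below one half, while a count of the leaves in a tree shows it to be at least one half. The variance must therefore vanish, which forces a sharp threshold. Higher rates and the remaining doubly transitive groups are not covered.
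\end{abstract}

\section{Introduction}\noindent
Symmetry alone can make a code optimal. Kudekar et al.~\cite{kkmpsu} proved that every sequence of doubly transitive binary linear codes achieves capacity on the Binary Erasure Channel (BEC) under bitwise decoding, and raised the question of extending this to all binary memoryless symmetric (BMS) channels. Their argument applies a sharp-threshold theorem to the event that a bit cannot be recovered. On the Binary Symmetric Channel (BSC), this event is replaced by a real-valued, non-monotone function of the noise, to which such theorems do not apply.

Progress has followed two routes. Reeves and Pfister~\cite{rp} and Abbe and Sandon~\cite{as} proved that Reed--Muller codes achieve capacity on BMS channels. These proofs and their extensions~\cite{camellia,nesting,fsc} combine symmetry with the presence of shorter codes of almost the same rate among the projections of the code. The second route transfers guarantees from the BEC through Samorodnitsky's inequality~\cite{sam,hss,aho}. It needs no such structure, but at rate $R$ it only reaches channels with Bhattacharyya parameter below $2^{1-R}-1$. An improvement is available when the relative distance is positive~\cite{kh}. To our knowledge, neither route gives capacity on the BSC for general affine-invariant codes.

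We obtain this conclusion from a hypothesis on the symmetry group only, at rates up to $4/5$. Our strategy resembles the proof by Vandenbroucque, Esposito and Gastpar~\cite{veg} that R\'enyi contraction coefficients are monotone in the order. They test the first-order optimality condition of an extremiser against a power of that extremiser, and confront the outcome with an independent bound on the same quantity. Here the extremiser is the Bayes estimator of a bit, and it is tested against odd functions of its own translates. The opposing bound is of a different nature, and no theorem of~\cite{veg} is used.

\subsection{Contributions and Organisation}\noindent
Section~\ref{sec:background} defines the codes under study and the \emph{primitive part} of a function of the noise. In Section~\ref{sec:properties}, we turn first-order optimality into a shift inequality and deduce that certain functions of the estimator have no primitive part. Section~\ref{sec:bounds} gives an upper and a lower bound on the primitive part of one further function, and combines them into a zero--one law. Section~\ref{sec:applications} contains the main result, Theorem~\ref{thm:capacity}, its application to affine-invariant codes, and the cases that we leave open. Proofs are collected in the appendices.

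\section{Background and Definitions}\label{sec:background}\noindent
We write $[n]\triangleq\{1,\dots,n\}$ and identify $\mathbb F_2$ with $\{\pm1\}$, so that a linear code is a subgroup of $\{\pm1\}^n$ under coordinatewise multiplication. Logarithms are natural, but rates, capacities and mutual informations are measured in bits. All objects come in sequences with $n\to\infty$, and the index is usually suppressed.

\subsection{Codes and Channels}\noindent
For a permutation group $\Gamma$ on $[n]$, let $\Gamma_x$ denote the stabiliser of $x$.

\begin{definition}\label{def:group}
A sequence of linear codes is \emph{strongly doubly transitive} if there are groups of coordinate permutations $\Lambda\leq\Gamma$ preserving the code, and numbers $D_n\to\infty$, such that
\begin{enumerate}[a)]
\item $\Lambda$ is doubly transitive,
\item every irreducible complex representation of $\Gamma_1$ that is non-trivial on $\Lambda_1$ has dimension at least $D_n$.
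\end{enumerate}
\end{definition}
Condition b) is a relative form of quasirandomness in the sense of Gowers~\cite{gowers}. All codes below are doubly transitive, and b) is assumed only where stated.

Let $X$ be uniform on the code $\calC$. For $\theta\in(0,1)$, let $\mu_\theta$ be the law of $n$ independent signs of mean $\theta$. The output of $\mathrm{BSC}(\frac{1-\theta}2)$ is $Y=XZ$ with $Z\sim\mu_\theta$, and its law is denoted by $P_\theta$. Writing $y_{-j}$ for $y$ without its $j$-th coordinate, we define the \emph{extrinsic estimator} and two associated quantities by
\[
f_j^\theta(y)\triangleq\E[X_j\mid Y_{-j}=y_{-j}],\qquad
F_j\triangleq\artanh(\theta f_j^\theta),\qquad
M_n(\theta)\triangleq\E_{\mu_\theta}\big[(f_j^\theta)^2\big].
\]
By transitivity, $M_n$ does not depend on $j$. Let $y^{(j)}$ be $y$ with its $j$-th sign reversed. Since $P_\theta(y_j\mid y_{-j})=\frac12(1+\theta y_jf_j^\theta(y))$,
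\begin{equation}\label{eq:gradient}
\log P_\theta(y)-\log P_\theta(y^{(j)})=2y_jF_j(y).
\end{equation}
Unless otherwise indicated, functions are evaluated at the noise $Z\sim\mu_\theta$, and $f_j$ stands for $f_j^\theta$.

\subsection{Polynomials and Primitive Tensors}\noindent
The products $u_U\triangleq\prod_{t\in U}(z_t-\theta)/\sqrt{1-\theta^2}$, $U\subseteq[n]$, form an orthonormal basis of $L^2(\mu_\theta)$. We write $\hat g(U)$ for the coefficients of $g$. The \emph{tensor} $\hat g_k\in\ell^2([n]^k)$ equals $\hat g(\{x_1,\dots,x_k\})$ on injective tuples and zero elsewhere. A polynomial is identified with its coefficients, so it can be evaluated under any $\mu_\rho$ by using the corresponding basis. We also set
\[
\widehat{g\diamond g'}(U)\triangleq\sum_{V\subseteq U}\hat g(V)\,\hat g'(U\setminus V).
\]
For homogeneous polynomials of degrees $a$ and $b$, the Cauchy--Schwarz inequality gives $\|g\diamond g'\|^2\leq\binom{a+b}a\|g\|^2\|g'\|^2$.

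Fix a free ultrafilter. Until Section~\ref{sec:applications}, and in the corresponding proofs, limits in $n$ are taken along it. For a finite set $A$ of \emph{slots}, let $\calU_A$ be the Hilbert space of bounded sequences $v=(v_n)$ with $v_n\in\ell^2([n]^A)$, modulo those with $\lim\|v_n\|=0$. For disjoint $A$ and $B$, the tensor product embeds $\calU_A\otimes\calU_B$ isometrically in $\calU_{A\cup B}$. For $B\subseteq A$, $v\in\calU_B$ and $w\in\calU_A$, the contraction over the slots in $B$ is $v\con w\in\calU_{A\setminus B}$.

\begin{definition}
For $A\neq\emptyset$, a tensor $v\in\calU_A$ is \emph{primitive} if, for every $\emptyset\neq B\subsetneq A$, the operator norm of $v_n$ as an $[n]^B\times[n]^{A\setminus B}$ matrix tends to zero. Equivalently, $v$ is orthogonal to every such $\calU_B\otimes\calU_{A\setminus B}$. Primitive tensors form a closed subspace $\calP_A$, with orthogonal projection $\Pi$.
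\end{definition}

\begin{lemma}\label{lem:tensors}
For a partition $\pi$ of $A$, let $\calP_\pi\triangleq\bigotimes_{B\in\pi}\calP_B$. Then:
\begin{enumerate}[a)]
\item If $v\in\calP_B$, $w\in\calP_\pi$ and $B\subseteq A$ is not a block of $\pi$, then $v\con w=0$.
\item $\calU_A$ is the orthogonal sum of the spaces $\calP_\pi$.
\item Primitivity is preserved by permuting slots, by applying permutations of $[n]$ or averaging over them, by restricting to injective tuples, and by restricting to tuples that avoid a given value.
\end{enumerate}
\proofin{app:tensors}
\end{lemma}

For a uniformly bounded sequence of functions $g$, we measure the primitive part by
\begin{equation}\label{eq:primitive}
\|\Pi g\|^2\triangleq\sum_{k\geq1}\frac{\|\Pi\hat g_k\|^2}{k!}\leq\lim\Var(g).
\end{equation}

\begin{definition}
A \emph{Gaussian direction} of degree $k\geq1$ is a sequence $G$ of homogeneous polynomials of degree $k$ and norm one, such that $\hat G_k$ is primitive and the maximal influence $\max_t\sum_{U\ni t}\hat G(U)^2$ tends to zero.
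\end{definition}
For $k\geq2$ the influence condition is automatic, since the rows of a matrix are bounded by its operator norm. The name reflects the central limit theorems of~\cite{dejong,npr}. Lemma~\ref{lem:tensors}b) is a limiting form of the regularity decompositions of~\cite{kane,ds}.

\section{Properties of the Extrinsic Estimator}\label{sec:properties}
\subsection{First-Order Optimality}\noindent
Call $g$ \emph{$j$-covariant} if it does not depend on $y_j$ and $g(xy)=x_jg(y)$ for all $x\in\calC$. The estimator $f_j$ is $j$-covariant, and it minimises the mean-square error. Its first-order condition $\E[(X_j-f_j(Y))g(Y)]=0$ reads
\begin{equation}\label{eq:foc}
\E_{\mu_\theta}[(1-f_j)g]=0\qquad\text{for every $j$-covariant }g,
\end{equation}
a form of the Nishimori identity~\cite{nishimori}. Covariance is preserved by composition with odd functions, which leads to the proper scoring rules of~\cite{savage}.

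\begin{definition}
A \emph{score} is a function $S:[-1,1]\to\mathbb R$ with $S'(t)=(1-t)\omega(t)$, where $\omega$ is even, continuous and positive.
\end{definition}

For $\theta<\theta_0<1$, we couple the two noise levels by
\begin{equation}\label{eq:coupling}
Z=Z^0\xi,\qquad Z^0\sim\mu_{\theta_0}\text{ and }\xi\sim\mu_{\theta/\theta_0}\text{ independent}.
\end{equation}

\begin{proposition}\label{prop:score}
For every score $S$ and every $j$-covariant $g$ with values in $[-1,1]$,
\begin{equation}\label{eq:regret}
\tfrac12(\min\omega)\,\E(f_j-g)^2\leq\E S(f_j)-\E S(g)\leq\tfrac12(\max\omega)\,\E(f_j-g)^2.
\end{equation}
Moreover, $M_n$ is non-decreasing, and
\begin{equation}\label{eq:increment}
\E\big(f_j^{\theta_0}(Z^0)-f_j^\theta(Z)\big)^2=M_n(\theta_0)-M_n(\theta).
\end{equation}
\proofin{app:score}
\end{proposition}

We call $\theta$ \emph{regular} if the non-decreasing function $M\triangleq\lim M_n$ is right-continuous at $\theta$. All but countably many values are regular.

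\subsection{Shifts along Gaussian Directions}\noindent
For each fixed $\xi$, the translate $y\mapsto f_j^\theta(y\xi)$ is covariant, so it cannot outperform $f_j^{\theta_0}$. This remains true after any reweighting of $\xi$. Exponential weights in a Gaussian direction shift that direction by a prescribed amount, however close $\theta_0$ is to $\theta$. The outcome is the following inequality.

\begin{theorem}\label{thm:shift}
Let $\theta$ be regular, $S$ a score and $G$ a Gaussian direction. Let $J$ be a random index independent of the noise, and let $Q_1,\dots,Q_n$ be homogeneous polynomials of a fixed degree $d\geq0$ with $\E\|Q_J\|^2\leq1$. Set
\[
\sigma_m\triangleq\lim\E\ip{S(f_J)}{G^{\diamond m}},\qquad
\tau_m\triangleq\lim\E\ip{F_J}{Q_J\diamond G^{\diamond m}}.
\]
Then there is a constant $K>0$ such that, for every $s\in\mathbb R$, both series below converge and
\begin{equation}\label{eq:shift}
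\Bigg(\sum_{m\geq1}\tau_m\frac{s^m}{m!}\Bigg)^2\leq-K\sum_{m\geq1}\sigma_m\frac{s^m}{m!}.
\end{equation}
\proofin{app:shift}
\end{theorem}

The right-hand side of~\eqref{eq:shift} is minimal at $s=0$, so $\sigma_1=0$. This gives the first consequence.

\begin{corollary}\label{cor:envelope}
If $\theta$ is regular, then $\|\Pi S(f_1)\|=0$ for every score $S$.
\proofin{app:envelope}
\end{corollary}

The second consequence concerns all coordinates at once. For $N\geq2$, define
\[
T^{(N)}(x_1,\dots,x_N)\triangleq n^{-1/2}\,\hat F_{x_1}(\{x_2,\dots,x_N\})
\]
on injective tuples, and zero elsewhere. By~\eqref{eq:gradient}, the coefficient of $\log P_\theta$ at $U\cup\{j\}$ is $\sqrt{1-\theta^2}\,\hat F_j(U)$ whenever $j\notin U$. Hence $T^{(N)}$ is symmetric in all its slots. It is also bounded and invariant under the symmetries of the code.

\begin{proposition}\label{prop:global}
If $\theta$ is regular, then $T^{(N)}$ is primitive for every $N\geq2$.
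\proofin{app:global}
\end{proposition}
In words, no single Gaussian direction affects a positive fraction of the estimators. Besides Theorem~\ref{thm:shift}, the proof uses a self-averaging argument of the kind familiar from Bayesian inference~\cite{barbier}.

\section{Bounds on the Primitive Part}\label{sec:bounds}
\subsection{Upper Bound via Scores}\noindent
The function $F_1$ is not a score of $f_1$, but it is well correlated with one. By Corollary~\ref{cor:envelope}, subtracting that score leaves the primitive part unchanged. A Kantorovich-type estimate controls what remains.

\begin{theorem}\label{thm:upper}
Let $\theta$ be regular and $\ell\triangleq\log\frac{1+\theta}{1-\theta}$. Then
\[
\|\Pi F_1\|^2\leq\left(\frac{\sinh\ell}{\sinh\ell+2\ell}\right)^2\lim\Var(F_1).
\]
\proofin{app:upper}
\end{theorem}

\subsection{Lower Bound via Leaf Counting}\noindent
The opposing bound comes from the fact that the $F_j$ are partial derivatives of one function.

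\begin{theorem}\label{thm:lower}
Let the codes be strongly doubly transitive and let $\theta$ be regular. Then
\[
\|\Pi F_1\|^2\geq\tfrac12\lim\Var(F_1).
\]
\proofin{app:lower}
\end{theorem}

Let us outline the argument. Fixing the value in slot $i$ of $T^{(N)}$ returns a tensor of $F_1$, which Lemma~\ref{lem:tensors} splits according to a partition $\pi_i$ of the other slots. We show that the $N$ splittings can be carried out simultaneously. The partitions then behave like the components left by deleting a vertex from a connected graph, and primitivity at slot $i$ means that $i$ is a leaf, in the sense that its deletion leaves one component. Proposition~\ref{prop:global} and the group hypothesis rule out bridges. Without bridges, at least half of the vertices are leaves.

\subsection{A Zero--One Law}\noindent
The factor in Theorem~\ref{thm:upper} increases with $\ell$. At $\theta=0.94$ we have $\ell=\log\frac{97}3>3.47$ and $\sinh\ell<16.16$, so the factor is below $0.49$. For $\theta\leq0.94$, the two bounds are therefore compatible only if $\lim\Var(F_1)=0$. Now~\eqref{eq:foc} gives $\E f_1=M_n(\theta)$, and hence
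\[
\Var(F_1)\geq\theta^2\Var(f_1)=\theta^2M_n(\theta)\big(1-M_n(\theta)\big).
\]
This proves the following statement.

\begin{corollary}\label{cor:zeroone}
For strongly doubly transitive codes, $M(\theta)\in\{0,1\}$ at every regular $\theta\in(0,0.94]$.
\end{corollary}

\section{Applications}\label{sec:applications}
\subsection{Capacity on Symmetric Channels}\noindent
The area theorem~\cite{mmru} locates the threshold in Corollary~\ref{cor:zeroone}. The result then passes to other channels because the BSC is the least capable BMS channel of a given capacity~\cite{sasoglu}.

\begin{theorem}\label{thm:capacity}
Consider a strongly doubly transitive sequence of codes whose rates converge to $R$. Let $Y$ be the output of a BMS channel $W$ of capacity $C(W)$, and assume $\min\{R,C(W)\}\leq\frac45$. Then:
\begin{enumerate}[a)]
\item $\frac1nI(X;Y)\to\min\{R,C(W)\}$,
\item If $R<C(W)$, the bit error probability of bitwise maximum a posteriori decoding tends to zero.
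\end{enumerate}
\proofin{app:capacity}
\end{theorem}

\subsection{Affine-Invariant Codes}\noindent
A code indexed by $\mathbb F_{2^m}$ is \emph{affine-invariant} if it is preserved by all maps $x\mapsto ax+b$ with $a\neq0$.

\begin{corollary}\label{cor:affine}
Theorem~\ref{thm:capacity} applies to:
\begin{enumerate}[a)]
\item affine-invariant binary linear codes of length $2^m$, whenever the least prime factor of $m$ tends to infinity,
\item binary linear codes indexed by $\mathbb F_q^d$ and invariant under translations and $\mathrm{SL}(d,q)$, whenever $d\geq2$ and $q^d\to\infty$.
\end{enumerate}
\proofin{app:affine}
\end{corollary}

\begin{example}
Affine-invariant codes correspond to the down-sets of $\{0,1\}^m$ that are closed under cyclic shifts, the dimension being the size of the down-set~\cite{klp}. Every limiting rate thus occurs. Along prime $m$, any choice of down-sets of limiting density $\frac12$ gives vanishing bit error probability on $\mathrm{BSC}(p)$ up to the Shannon limit $p\approx0.110$. The Bhattacharyya condition of~\cite{hss} stops at $p\approx0.045$.
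\end{example}

\begin{remark}
Theorem~\ref{thm:capacity} falls short of the full question of~\cite{kkmpsu} in two respects. First, the factor in Theorem~\ref{thm:upper} exceeds $\frac12$ for $\theta$ close to one, which is the only reason for the bound on the rate. Second, Definition~\ref{def:group} does not cover the groups $\mathrm{PSL}(2,q)$ of quadratic residue codes, nor all affine-invariant codes when $m$ has a bounded prime factor. Its condition b) enters only in the first step of the proof of Lemma~\ref{lem:slices}. We do not know whether either restriction is necessary.
\end{remark}

\appendices
\section{Technical Results on Primitive Tensors}
\subsection{Proof of Lemma~\ref{lem:tensors}}\label{app:tensors}\noindent
For Part a), we may assume $w=\bigotimes_{B'\in\pi}w_{B'}$. Choose a block $B'$ meeting $B$. Since $B'\neq B$, the set $B\cap B'$ is a proper subset of $B$ or of $B'$. The contraction of $v$ with $w_{B'}$ over $B\cap B'$ is thus a product of two matrices, one with vanishing operator norm and the other with bounded Frobenius norm. It vanishes, and the remaining contractions are bounded operations.

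Orthogonality in Part b) follows from Part a). Since $\calU_A$ is spanned by $\calP_A$ and the spaces $\calU_B\otimes\calU_{A\setminus B}$, induction on $|A|$ shows that the $\calP_\pi$ span it.

For Part c), permutations and averages do not increase the largest of the operator norms involved. Multiplying by the indicator of $\{x_a=x_b\}$ either deletes rows or columns, or retains a block-diagonal part, so it does not increase them either. Restriction to injective tuples is a finite signed combination of products of such maps. Avoiding a value only deletes rows and columns.

\subsection{Hermite Polynomials of a Gaussian Direction}\noindent
Let $\He_m$ be the Hermite polynomials, with $\He_0=1$ and $\He_{m+1}(x)=x\He_m(x)-m\He_{m-1}(x)$.

\begin{lemma}\label{lem:hermite}
Let $G$ be a Gaussian direction and fix $\rho\in(0,1)$. For every $m$, we have $\He_m(G)-G^{\diamond m}\to0$ in $L^2(\mu_\rho)$ and $\|G^{\diamond m}\|^2\to m!$.
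\end{lemma}
\begin{proof}
Let $k$ be the degree of $G$, and put $g=G^{\diamond m}$. The basis variables satisfy $u_t^2=1+cu_t$ for a constant $c$. In the expansion of $Gg$, each index shared by two monomials therefore either disappears or survives. Group the terms by the numbers $r$ and $l$ of indices of the two kinds.

If $l\geq1$, the Cauchy--Schwarz inequality bounds the squared norm of the group by a constant times $\sum_t\|\hat G_k(t,\cdot)\|^2\|\hat g_{km}(t,\cdot)\|^2$, which vanishes with the influences of $G$. If $l=0<r<k$, the group vanishes by primitivity. The group $l=r=0$ is $G^{\diamond(m+1)}$.

The remaining group has tensor $\frac1{k!}\hat G_k\con\hat g_{km}$. As the influences vanish, $\hat g_{km}$ is, up to $o(1)$, the sum of $\hat G_k^{\otimes m}$ over the ordered partitions of the slots into $m$ blocks of size $k$. By Lemma~\ref{lem:tensors}a), only those in which the contracted slots form a block contribute. Since $\|\hat G_k\|^2=k!$, we obtain
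\[
G\cdot G^{\diamond m}=G^{\diamond(m+1)}+mG^{\diamond(m-1)}+o(1)\qquad\text{in }L^2(\mu_\rho).
\]
On polynomials of bounded degree, the $L^4(\mu_\rho)$-norm is at most a constant times the $L^2(\mu_\rho)$-norm~\cite[Chapter 10]{odonnell}. Multiplication by $G$ thus preserves $o(1)$ errors, and the first claim follows by induction. It gives $\E\He_m(G)\to0$ for $m\geq1$, so the moments of $G$ converge to Gaussian moments. In particular, $\E\He_m(G)^2\to m!$.
\end{proof}

\section{Proofs for Section~\ref{sec:properties}}\noindent
In the coupling~\eqref{eq:coupling}, we keep $\theta_0\leq\frac{1+\theta}2$ and write $\rho\triangleq\theta/\theta_0$ and $\Delta\triangleq M(\theta_0)-M(\theta)$. The letter $K$ denotes constants that depend on neither $n$ nor $\theta_0$. The standardised coordinates $u_t,u_t^0,v_t$ of $Z,Z^0,\xi$ satisfy
\begin{equation}\label{eq:basis}
u_t=\alpha u_t^0+\beta v_t+\gamma u_t^0v_t,\qquad
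\alpha=\rho\sqrt{\frac{1-\theta_0^2}{1-\theta^2}},\quad
\beta=\theta_0\sqrt{\frac{1-\rho^2}{1-\theta^2}},
\end{equation}
with $\alpha^2+\beta^2+\gamma^2=1$. Both $\alpha$ and $\beta$ lie in $(0,1)$. If $\theta$ is regular, then $\alpha\to1$ and $\Delta\to0$ as $\theta_0\downarrow\theta$.

\subsection{Proof of Proposition~\ref{prop:score}}\label{app:score}\noindent
Write $S=\chi-\psi$, where $\chi$ is odd, $\chi'=\omega$ and $\psi'(t)=t\omega(t)$. Applying~\eqref{eq:foc} to $\chi(g)$ gives $\E S(g)=\E[f_j\chi(g)-\psi(g)]$. The same holds for $g=f_j$, so
\[
\E S(f_j)-\E S(g)=\E\int_g^{f_j}(f_j-t)\,\omega(t)\,\mathrm dt,
\]
which proves~\eqref{eq:regret}. For $S(t)=2t-t^2$ we have $\omega=2$, and $\E S(f_j)=M_n(\theta)$ by~\eqref{eq:foc}. Apply~\eqref{eq:regret} at level $\theta_0$ to $g(y)=f_j^\theta(y\xi)$ and average over $\xi$ to obtain~\eqref{eq:increment}.

\subsection{Proof of Theorem~\ref{thm:shift}}\label{app:shift}\noindent
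Let $k$ be the degree of $G$. By Lemma~\ref{lem:hermite},
\begin{equation}\label{eq:growth}
\sigma_m^2\leq K\,m!,\qquad\tau_m^2\leq K\binom{d+km}d\,m!,
\end{equation}
so both series are entire. Define
\begin{align*}
L(\xi)&\triangleq\E S\big(f_J^{\theta_0}(Z^0)\big)-\E\big[S\big(f_J^\theta(Z)\big)\,\big|\,\xi\big],\\
\delta&\triangleq F_J(Z)-\artanh\big(\theta f_J^{\theta_0}(Z^0)\big).
\end{align*}
Proposition~\ref{prop:score} at level $\theta_0$, together with the Lipschitz continuity of $t\mapsto\artanh(\theta t)$, gives $\E[\delta^2\mid\xi]\leq KL(\xi)$ for \emph{every} $\xi$, and $\lim\E L\leq K\Delta$.

Let $q=\sum_mc_m\He_m$ be a non-negative polynomial. Since $(J,Z^0)$ is independent of $\xi$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:cs}
\Big(\E\big[q(G(\xi))\,Q_J(Z^0)\,\delta\big]\Big)^2\leq K\,\E\big[q(G(\xi))\big]\,\E\big[q(G(\xi))L(\xi)\big].
\end{equation}
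We let $n\to\infty$, replacing $\He_m(G)$ by $G^{\diamond m}$. By~\eqref{eq:basis}, for every function $g$,
\[
\E\big[g(Z)\,u_U^0v_V\big]=\alpha^{|U\setminus V|}\beta^{|V\setminus U|}\gamma^{|U\cap V|}\,\hat g(U\cup V).
\]
On the left of~\eqref{eq:cs}, the terms with $U\cap V\neq\emptyset$ vanish in the limit. Indeed, each set $U\cup V$ arises from boundedly many pairs, and
\[
\sum_{U\cap V\neq\emptyset}\hat Q_j(U)^2\,\widehat{G^{\diamond m}}(V)^2\leq d\,\|Q_j\|^2\max_t\sum_{V\ni t}\widehat{G^{\diamond m}}(V)^2=o(1)\|Q_j\|^2.
\]
Therefore,
\[
\Bigg(c_0\varepsilon_1+\alpha^d\sum_{m\geq1}c_m\beta^{km}\tau_m\Bigg)^2\leq Kc_0\Bigg(c_0\varepsilon_0-\sum_{m\geq1}c_m\beta^{km}\sigma_m\Bigg),
\]
where $\varepsilon_0\triangleq\lim\E L$ and $\varepsilon_1\triangleq\lim\E[Q_J(Z^0)\delta]$ satisfy $0\leq\varepsilon_0\leq K\Delta$ and $\varepsilon_1^2\leq K\Delta$.

Set $t=s\beta^{-k}$ and take $q(x)=e^{-t^2/2}\sum_{l=0}^{2r}(tx)^l/l!$, which is positive. As $r\to\infty$, it converges to $e^{tx-t^2/2}$ in Gaussian $L^2$, that is, $\sum_mm!\,(c_m-t^m/m!)^2\to0$. By~\eqref{eq:growth} and $\beta<1$, we may pass to the limit, which replaces $c_m\beta^{km}$ by $s^m/m!$. Letting $\theta_0\downarrow\theta$ with $s$ fixed proves~\eqref{eq:shift}.

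\subsection{Proof of Corollary~\ref{cor:envelope}}\label{app:envelope}\noindent
Theorem~\ref{thm:shift} with $J=1$ and $Q_j=0$ gives $\lim\ip{S(f_1)}G=0$ for every Gaussian direction. For $k\geq2$, the primitive part of the $k$-th tensor of $S(f_1)$ is symmetric and supported on injective tuples, because $\Pi$ commutes with the corresponding projections by Lemma~\ref{lem:tensors}c). If non-zero, it would normalise to a Gaussian direction correlated with $S(f_1)$. For $k=1$, double transitivity makes the tensor constant on $[n]\setminus\{1\}$. Its influences then vanish, and the same argument applies.

\subsection{Proof of Proposition~\ref{prop:global}}\label{app:global}\noindent
With $\phi=\artanh(\theta t)$, set
\[
S_\star(t)\triangleq\theta(2\phi+\sinh2\phi)+1-\cosh2\phi.
\]
Its derivative is $4\theta\phi'\cosh^2(\phi)\,(1-t)$, so it is a score.

\begin{lemma}\label{lem:average}
If $\theta$ is regular, then for every $k\geq1$ the degree-$k$ part of $\frac1n\sum_jS_\star(f_j)$ tends to zero in $L^2(\mu_\theta)$.
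\end{lemma}
\begin{proof}
Consider the bounded, $\calC$-invariant function
\[
\bar S(y)\triangleq\frac1n\sum_j\big(2y_jF_j+1-e^{-2y_jF_j}\big)
=\frac1n\sum_jS_\star(f_j)+\frac1n\sum_j(y_j-\theta)(2F_j+\sinh2F_j).
\]
Each monomial of degree $k$ appears in at most $k$ terms of the last sum, whose degree-$k$ part thus has squared norm $O(k/n)$. It suffices to treat $\bar S$.

For a law $\nu$ on $\{\pm1\}^n$, let $\calJ(\nu)\triangleq\sum_jD_{\sf KL}(\nu\|\nu^{(j)})$, where $\nu^{(j)}$ is the image of $\nu$ under $y\mapsto y^{(j)}$. When every sign flips at rate $\frac12$, the entropy $H$ grows at rate $\frac12\calJ$, and $\calJ$ is non-increasing by data processing. The inequality $D_{\sf KL}(\nu\|\nu')\geq\E_\nu g+1-\E_{\nu'}e^g$, applied with $g=2y_jF_j$, gives $\calJ(\nu)\geq n\E_\nu\bar S$. By~\eqref{eq:gradient}, equality holds for $\nu=P_\theta$, and
\begin{equation}\label{eq:fisher}
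\tfrac1n\calJ(P_\theta)=\E\bar S=2\theta\,\E\artanh(\theta f_1^\theta).
\end{equation}
It follows from~\eqref{eq:increment} that $\eta\triangleq\lim\frac1n\big(\calJ(P_{\theta_0})-\calJ(P_\theta)\big)\geq0$ tends to zero as $\theta_0\downarrow\theta$.

Let $\mathcal E$ be an event determined by $Z^0$, with probability bounded away from zero. Let $\nu_0$ and $\nu$ be the laws of $XZ^0$ and $XZ$ given $\mathcal E$. Their densities with respect to $P_{\theta_0}$ and $P_\theta$ are bounded. Moreover, $\log P_\theta(XZ)=\log P_\theta(Z)$ has variance $O(n)$, by~\eqref{eq:gradient} and the Efron--Stein inequality. Hence
\[
H(\nu)=-\E_\nu\log P_\theta-D_{\sf KL}(\nu\|P_\theta)=H(P_\theta)+O(\sqrt n),
\]
and likewise $H(\nu_0)=H(P_{\theta_0})+O(\sqrt n)$. Flipping for time $t=\log(1/\rho)$ maps $\nu_0$ to $\nu$ and $P_{\theta_0}$ to $P_\theta$, so
\[
\tfrac t2\calJ(\nu)\leq H(\nu)-H(\nu_0)\leq\tfrac t2\calJ(P_{\theta_0})+O(\sqrt n).
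\]
Thus the bounded, centred variable $V\triangleq\E[\bar S(Z)\mid Z^0]-\E\bar S$ satisfies $\lim\E[V\mid\mathcal E]\leq\eta$. Consequently, $\{V>\eta+\varepsilon\}$ has vanishing probability for every $\varepsilon>0$, and $\lim\E V^2\leq K\lim\E|V|\leq2K\eta$. By~\eqref{eq:basis}, $\E V^2$ is at least $\alpha^{2k}$ times the squared norm of the degree-$k$ part of $\bar S$. Letting $\theta_0\downarrow\theta$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Apply Theorem~\ref{thm:shift} with $S=S_\star$ and $J$ uniform. By Lemma~\ref{lem:average}, every $\sigma_m$ with $m\geq1$ vanishes, and hence so does $\tau_1$. That is,
\begin{equation}\label{eq:noglobal}
\lim\frac1n\sum_j\ip{F_j}{Q_j\diamond G}=0
\end{equation}
for every Gaussian direction $G$ and all homogeneous $Q_j$ of a fixed degree with $\sum_j\|Q_j\|^2=O(n)$.

By Lemma~\ref{lem:tensors}b) and the symmetry of $T^{(N)}$, it suffices to show $\langle T^{(N)},w\otimes v\rangle=0$ when $v\in\calP_B$, $1\notin B$ and $w\in\calU_{[N]\setminus B}$. We may symmetrise $v$ and each $w(j,\cdot)$, and restrict them to injective tuples. If $|B|=1$, we may also delete the $O(\sqrt n)$ entries of $v$ larger than $n^{-1/4}$ in absolute value. Indeed, by transitivity, the tuples using one of these values in the slot $B$ carry squared mass $O(n^{-1/2})$ under $T^{(N)}$. Now $v$ is zero or a multiple of the tensor of a Gaussian direction. The inner product is then a constant multiple of~\eqref{eq:noglobal}, where $Q_j$ has tensor $\sqrt n\,w(j,\cdot)$.
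\end{proof}

\section{Proofs for Section~\ref{sec:bounds}}
\subsection{Proof of Theorem~\ref{thm:upper}}\label{app:upper}\noindent
Let $\phi(t)=\artanh(\theta t)$ and $S(t)=\phi(t)+\frac1{2\theta}\log(1-\theta^2t^2)$. Since $S'(t)=(1-t)\phi'(t)$, this is a score. Put $a=|f_1|$. Testing~\eqref{eq:foc} against odd functions of $f_1$ gives $\E[\sgn f_1\mid a]=a$. The conditional means of $F_1$ and $S(f_1)$ given $a$ are therefore
\[
U(a)=a\phi(a)\qquad\text{and}\qquad V(a)=a\phi(a)+\tfrac1{2\theta}\log(1-\theta^2a^2).
\]
As $S-\phi$ is even, for every constant $c$ we have
\begin{equation}\label{eq:total}
\Var\big(F_1-cS(f_1)\big)=(1-c)^2\,\E\Var(F_1\mid a)+\Var\big(U(a)-cV(a)\big).
\end{equation}
On $(0,1]$ we have $V'=\phi>0$ and
\[
1\leq\frac{U'}{V'}=1+\frac{\sinh2\phi}{2\phi}\leq\kappa\triangleq1+\frac{\sinh\ell}\ell.
\]
Choose $c=\frac{2\kappa}{\kappa+1}$ and set $\varepsilon=\frac{\kappa-1}{\kappa+1}=\frac{\sinh\ell}{\sinh\ell+2\ell}$. Then $|1-c|=\varepsilon$ and $|U'-cV'|\leq\varepsilon U'$. Expressing the variance through two independent copies of $a$ gives $\Var(U-cV)\leq\varepsilon^2\Var(U)$, so~\eqref{eq:total} is at most $\varepsilon^2\Var(F_1)$. Finally, $\|\Pi F_1\|=\|\Pi(F_1-cS(f_1))\|$ by Corollary~\ref{cor:envelope}, and~\eqref{eq:primitive} concludes the proof.

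\subsection{Proof of Theorem~\ref{thm:lower}}\label{app:lower}\noindent
We begin with the combinatorial step.

\begin{lemma}\label{lem:leaves}
Let $N\geq2$ and, for each $i\in[N]$, let $\pi_i$ be a partition of $[N]\setminus\{i\}$. For $j\neq i$, let $O_{i|j}$ be the union of the blocks of $\pi_i$ that do not contain $j$. Suppose that, for all $i\neq j$,
\begin{equation}\label{eq:compatible}
O_{i|j}\cap O_{j|i}=\emptyset\qquad\text{and}\qquad O_{i|j}\cup O_{j|i}\neq[N]\setminus\{i,j\}.
\end{equation}
Call $i$ a leaf if $\pi_i$ has a single block. Then there are at least $N/2$ leaves.
\end{lemma}
\begin{proof}
We show by induction on $|B|$ that every block $B$ of any $\pi_i$ contains at least $|B|/2+1$ leaves. Summing over the blocks of $\pi_1$ then proves the lemma.

For $j\in B$, set $D_j=\{j\}\cup O_{j|i}$. By~\eqref{eq:compatible}, $D_j\subsetneq B$. We claim that any two of these sets are nested or disjoint. Suppose first that $k\in O_{j|i}$. Then $i\in O_{j|k}$, so $i\notin O_{k|j}$ and $O_{k|i}=O_{k|j}$. The latter set lies in the block of $\pi_j$ containing $k$, and hence $D_k\subseteq D_j$. If instead $j\neq k$, $k\notin O_{j|i}$ and $j\notin O_{k|i}$, then $O_{j|i}=O_{j|k}$ and $O_{k|i}=O_{k|j}$, so $D_j\cap D_k=\emptyset$.

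The maximal sets $D_j$ thus partition $B$ into at least two parts. Each contains at least $(|D_j|+1)/2$ leaves. This is clear if $j$ is a leaf, and otherwise follows from the induction hypothesis for the blocks forming $O_{j|i}$. Adding these bounds completes the induction.
\end{proof}

Fix $N\geq2$. Let $\calT\subseteq\calP_{[N]}$ be the space of primitive tensors that are $\Gamma$-invariant and supported on injective tuples. We always use representatives for which invariance and support conditions hold exactly. The \emph{slice} of $T$ at slot $i$ is $\sqrt n\,T|_{x_i=1}$. Slicing maps $\Lambda$-invariant tensors isometrically onto $\Lambda_1$-invariant ones, and likewise for $\Gamma$.

For $x\in\{1,2\}$, let $\calQ_B^x$ consist of the $v\in\calP_B$ that are
\begin{enumerate}[(i)]
\item $\Lambda_x$-invariant,
\item orthogonal to all $\Lambda$-invariant tensors,
\item supported on injective tuples avoiding $x$.
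\end{enumerate}
For a $\Lambda_x$-invariant $v$, write $v^z=hv$, where $h\in\Lambda$ maps $x$ to $z$. For $v,w\in\calQ_B^1$, double transitivity makes $\langle v^z,w^{z'}\rangle$ the same for all $z\neq z'$. This common value tends to zero, because $\frac1n\sum_zv^z\to0$ by (ii). In particular,
\begin{equation}\label{eq:private}
\calQ_B^1\perp\calQ_B^2\qquad\text{and}\qquad
\lim\frac1n\sum_z\ip{w}{v^z}^2=0\quad\text{for }v\in\calQ_B^1,\ w\in\calU_B.
\end{equation}
Moreover, by (i) and (iii), each value other than $x$ in a given slot of $v$ carries squared mass $\|v\|^2/(n-1)$.

\begin{lemma}\label{lem:slices}
Let $t$ be the slice of $T\in\calT$ at slot $i$, and let $t_\pi$ be its component in $\calP_\pi$. Then $t_\pi\in\bigotimes_{B\in\pi}\calQ_B^1$, and $t_\pi$ is the slice of an element $E_{i,\pi}T$ of $\calT$.
\end{lemma}
\begin{proof}
Fix $B\in\pi$ and an elementary tensor $w\in\bigotimes_{B'\neq B}\calP_{B'}$. We show that $w\con t$ satisfies (i)--(iii) with $x=1$.

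Let $v$ be orthogonal to the $\Lambda_1$-invariant vectors. It only involves representations of $\Gamma_1$ of dimension at least $D_n$. For $g$ uniform in $\Gamma_1$, Schur's orthogonality relations thus give $\E\ip{gv}v^2\leq\|v\|^4/D_n$. As $t$ is $\Gamma_1$-invariant,
\[
\ip t{v\otimes w}^2=\ip t{\E[gv\otimes gw]}^2\leq\|t\|^2\,\E\big[\ip{gv}v\ip{gw}w\big]\leq\frac{\|t\|^2\|v\|^2\|w\|^2}{\sqrt{D_n}}\to0.
\]
This proves (i). If $v$ is $\Lambda$-invariant, then $v\con t$ is the slice of $v\con T$, which vanishes by primitivity. This proves (ii), and (iii) is inherited from $T$.

By Lemma~\ref{lem:tensors}c), $\Pi$ commutes with the projections defining (i)--(iii). Hence $w\con t_\pi=\Pi(w\con t)$ belongs to $\calQ_B^1$. As $B$ and $w$ were arbitrary, the first assertion follows.

Every sequence of elements of $\Gamma_1$ preserves the spaces $\calP_\pi$ and fixes $t$, so it fixes $t_\pi$. Choosing for each $n$ the element that moves a representative of $t_\pi$ the most, we see that $t_\pi$ equals its $\Gamma_1$-average. It is therefore the slice of a $\Gamma$-invariant tensor. By the first assertion, this tensor is in the closed span of tensors of the form
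\[
T'=n^{-1/2}\sum_ze_z\otimes\bigotimes_{B\in\pi}v_B^z,\qquad v_B\in\calQ_B^1,
\]
where the unit vector $e_z$ occupies slot $i$. Each $T'$ has squared mass $O(1/n)$ on non-injective tuples. To see that it is primitive, let $w\in\calP_A$ with $i\notin A$. Then
\[
\|w\con T'\|^2=\lim\frac1n\sum_z\Big\|w\con\bigotimes_Bv_B^z\Big\|^2.
\]
If $A\in\pi$, this vanishes by~\eqref{eq:private}. Otherwise it vanishes by Lemma~\ref{lem:tensors}a), applied to the value of $z$ giving the largest term. Every partition of $[N]$ with at least two blocks has a block avoiding $i$, so $T'$ is primitive.
\end{proof}

For each $i$, the maps $E_{i,\pi}$ are thus mutually orthogonal projections of $\calT$ that sum to the identity.

\begin{lemma}\label{lem:commute}
The projections $E_{i,\pi}$ commute. If $E_{1,\pi_1}\cdots E_{N,\pi_N}\neq0$, then $\pi_1,\dots,\pi_N$ satisfy~\eqref{eq:compatible}.
\end{lemma}
\begin{proof}
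Fix $i\neq j$ and set $A=[N]\setminus\{i,j\}$. By double transitivity, $\iota T\triangleq n\,T|_{x_i=1,\,x_j=2}$ defines an isometry from $\calT$ into $\calU_A$. Using~\eqref{eq:private}, split each $\calP_B$ into $\calQ_B^1$, $\calQ_B^2$ and their orthogonal complement, and give these summands the colours $1$, $2$ and $0$. Then $\calU_A$ is an orthogonal sum indexed by coloured partitions of $A$.

Let $v\in\calQ_B^1$ with $j\in B$, and put $v'=\sqrt n\,v|_{x_j=2}$. For $B'\subseteq B\setminus\{j\}$ and $w\in\calQ_{B'}^1$, the tensor $w\con v$ is $\Lambda_1$-invariant and vanishes by primitivity. Since $\Lambda_1$ is transitive on $[n]\setminus\{1\}$, we get $\|w\con v'\|=\|w\con v\|=0$. Thus $v'$ has no component with a block of colour $1$.

By Lemma~\ref{lem:slices}, it follows that in every component of $\iota E_{i,\pi}T$, the blocks of colour $1$ are exactly the blocks of $\pi$ not containing $j$. These blocks determine $\pi$. Hence $\iota$ intertwines $E_{i,\pi}$ with the projection that prescribes the blocks of colour $1$. In the same way, it intertwines $E_{j,\pi'}$ with the projection that prescribes the blocks of colour $2$. The two prescribing projections commute, and so do $E_{i,\pi}$ and $E_{j,\pi'}$. Blocks of different colours are disjoint, which gives the first condition in~\eqref{eq:compatible}.

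For the second, it suffices to show that $\iota T$ has no component using only the colours $1$ and $2$. Such components are spanned by products $v\otimes w$, where $v$ is $\Lambda_1$-invariant and $w$ is $\Lambda_2$-invariant, either being possibly a scalar. By the double transitivity of $\Lambda$,
\[
\ip{\iota T}{v\otimes w}=\ip T{\Big(n^{-1/2}\sum_ze_z\otimes v^z\Big)\otimes\Big(n^{-1/2}\sum_ze_z\otimes w^z\Big)},
\]
where the unit vectors occupy slots $i$ and $j$, respectively. This vanishes because $T$ is primitive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $E_i$ be the projection $E_{i,\pi}$ for the partition with one block. Lemmas~\ref{lem:leaves} and~\ref{lem:commute} give $\sum_i\|E_iT\|^2\geq\frac N2\|T\|^2$ on $\calT$. By Proposition~\ref{prop:global}, this applies to $T^{(N)}$, each of whose slices is the tensor of order $N-1$ of $F_1$. At least half of the squared norm of that tensor is therefore primitive. Summing over $N$,
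\[
\|\Pi F_1\|^2\geq\frac12\sum_{k\geq1}\lim\sum_{|U|=k}\hat F_1(U)^2.
\]
It remains to check that no variance escapes to unbounded degrees. By~\eqref{eq:basis} and~\eqref{eq:increment},
\[
\lim\sum_U\big(1-\alpha^{2|U|}\big)\hat F_1(U)^2=\lim\E\Var\big(F_1(Z)\mid Z^0\big)\leq K\Delta.
\]
The limiting mass in degrees above $k$ is thus at most $K\Delta/(1-\alpha^{2k})$. Letting $k\to\infty$ and then $\theta_0\downarrow\theta$ shows that the series above sums to $\lim\Var(F_1)$.
\end{proof}

\section{Proofs for Section~\ref{sec:applications}}
\subsection{Proof of Theorem~\ref{thm:capacity}}\label{app:capacity}\noindent
It suffices to prove the claims along some subsequence of any given subsequence. By Helly's selection theorem, we may therefore assume that $M_n\to M$ pointwise in the ordinary sense.

\textbf{Part a) for the BSC:} Let $I_n(\theta)=\frac1nI(X;XZ)$, and let $c(\theta)$ be the capacity of $\mathrm{BSC}(\frac{1-\theta}2)$. By~\eqref{eq:fisher}, $\frac{\mathrm d}{\mathrm d\theta}H(P_\theta)=-\frac1{2\theta}\calJ(P_\theta)=-n\E F_1$, so
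\[
I_n'(\theta)=c'(\theta)-\frac{\E F_1}{\log2},\qquad c'(\theta)=\frac{\artanh\theta}{\log2}.
\]
Since $\E F_1=\E[f_1F_1]\geq0$, we have $0\leq I_n'\leq c'$. Recall that $\E f_1^2=M_n$ and $\E(1-f_1)^2=1-M_n$. Hence $I_n'\to c'$ where $M=0$, and $I_n'\to0$ where $M=1$.

Let $\theta^\star$ be the supremum of the $\theta\in(0,0.94]$ with $M(\theta)=0$, or zero if there are none. Suppose first that $\theta^\star<0.94$. Then Corollary~\ref{cor:zeroone} and monotonicity give $M=1$ on $(\theta^\star,1)$, and dominated convergence yields $I_n(\theta)\to c(\min\{\theta,\theta^\star\})$ on $[0,1]$. Taking $\theta=1$ shows that $c(\theta^\star)=R$, as required.

If $\theta^\star=0.94$, then $I_n(\theta)\to c(\theta)$ on $[0,0.94]$, so $R\geq c(0.94)>0.805$. The hypothesis then forces $c(\theta)\leq\frac45$, and the claim again follows.

\textbf{Part a) for general $W$:} We recall the comparison of~\cite{sasoglu}. The channel $W$ is equivalent to a BSC with a random crossover probability $q\in[0,\frac12]$ known to the receiver. Let $h$ be the binary entropy, let $*$ denote binary convolution, and choose $p\leq\frac12$ with $h(p)=\E h(q)$. Mrs.\ Gerber's Lemma~\cite{wz} states that $u\mapsto h(r*h^{-1}(u))$ is convex. For every input bias $r$, it gives
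\[
\E\big[h(r*q)-h(q)\big]\geq h(r*p)-h(p).
\]
Thus $W$ conveys at least as much information as $\mathrm{BSC}(p)$ under every input law. Conditioning on the other outputs and replacing one channel at a time gives $I(X;Y)\geq nI_n(1-2p)$. The two channels have the same capacity, and $\frac1nI(X;Y)$ exceeds neither the rate nor the capacity. This proves Part a).

\textbf{Part b):} Choose $\delta>0$ with $(1-\delta)C(W)>R$, and obtain $Y'$ by erasing each coordinate of $Y$ independently with probability $\delta$. Part a) for this BMS channel gives $I(X;Y\mid Y')=o(n)$. By the chain rule over the erased coordinates, and since further outputs can only reduce the information that $Y_j$ carries about $X_j$,
\[
I(X;Y\mid Y')\geq\delta\sum_jI(X_j;Y_j\mid Y_{-j}).
\]
The mutual information across $W$ is concave in the input bias $r$, vanishes at $r\in\{0,1\}$, and equals $C(W)$ at $r=\frac12$. It is thus at least $2C(W)\min\{r,1-r\}$. Each term of the sum is therefore at least $2C(W)$ times the optimal error probability for $X_j$ given $Y_{-j}$. This probability does not depend on $j$, so it tends to zero.

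\subsection{Proof of Corollary~\ref{cor:affine}}\label{app:affine}\noindent
For Part a), we first recall why the code is invariant under $x\mapsto x^2$. This is clear for the full space. Any other affine-invariant code is a proper ideal in the group algebra of the translation group. As this is a $2$-group, the code has only even weights. It is then the extension of a binary cyclic code, and such codes are preserved by $x\mapsto x^2$ because $c(t^2)=c(t)^2$ for binary polynomials.

Take $\Lambda=\mathrm{AGL}(1,2^m)$, and let $\Gamma$ be generated by $\Lambda$ and $x\mapsto x^2$. The stabilisers of the origin are $\mathbb F_{2^m}^\times$ and $\mathbb F_{2^m}^\times\rtimes\mathbb Z_m$. A representation of the latter that is non-trivial on the former contains a character $\chi\neq1$ together with all its conjugates $\chi^{2^i}$. Their number divides $m$, and exceeds one since $\chi^2\neq\chi$. We may thus take $D_n$ to be the least prime factor of $m$.

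For Part b), take $\Lambda=\Gamma=\mathbb F_q^d\rtimes\mathrm{SL}(d,q)$, which is doubly transitive for $d\geq2$. With finitely many exceptions, every non-trivial irreducible complex representation of $\mathrm{SL}(d,q)$ has dimension at least $(q^{d-1}-1)/2$~\cite{ls}. This tends to infinity with $q^d$.
\end{document}
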